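\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\const}{\mathrm{const}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Tight Bounds for the $(h,k)$-Server Problem on Bounded Depth Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $(h,k)$-server problem, in which an online algorithm with $k\ge(1+\epsilon)h$ servers competes against an offline optimum with $h$ servers. On trees of depth $d$, the best known deterministic ratio was exponential in $d$, and the best lower bound was $\Omega(\log d)$.

We show that for every fixed $\epsilon>0$ and large $h$ the answer is $\Theta(\sqrt d)$. The algorithm is deterministic and allows arbitrary edge lengths. The lower bound holds on HSTs, for randomized algorithms, and for every $k$. On HSTs of unrestricted depth the ratio is $\Theta(\sqrt{\log h})$, where the previous bounds were $\Omega(\log\log h)$ and, for deterministic algorithms, $O(h)$. When $\epsilon$ tends to zero, we show that the deterministic ratio on depth-$d$ trees is $\sqrt d+1/\epsilon$ up to logarithmic factors.
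\end{abstract}

\section{Introduction}

In the $k$-server problem \cite{MMS}, an online algorithm controls $k$ servers in a metric space. It must bring a server to each request, and it pays the distance traveled. In the $(h,k)$-server problem its cost is measured against an offline optimum that has only $h\le k$ servers. On uniform metrics, a constant fraction of extra servers lowers the competitive ratio from $h$ to a constant. We determine how much of this effect survives on a tree of depth $d$.

\subsection{Previous work}

Without extra servers, the deterministic ratio is at least $h$ \cite{MMS} and at most $2h-1$ \cite{KP}; a recent preprint lowers the upper bound to $h$ \cite{CKZ}. With $k$ servers, the ratio on uniform metrics is $k/(k-h+1)$ \cite{ST}.

Bansal, Eli\'a\v{s}, Je\.z and Koumoutsos \cite{BEJK} gave a deterministic algorithm for depth-$d$ trees with ratio $O(d(2d/\epsilon)^{d+1})$ for $k=(1+\epsilon)h$, and $O(d\,2^{d+1})$ for $k\ge2^dh$. To our knowledge these bounds have not been improved. They asked whether the ratio must grow with $d$, and whether $o(h)$ is achievable on other metrics, such as the line. Bienkowski et al.~\cite{BBCJ} answered the first question with lower bounds of $\Omega(\log d)$ and $\Omega(\log\log h)$.

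\medskip\noindent{\bf Fractional and randomized algorithms.}
Building on \cite{BCLLM}, Buchbinder et al.~\cite{BGMN} obtained a fractional algorithm with ratio $O(d\log(1/\epsilon))$ on depth-$d$ trees, and a randomized one with ratio $O(\min\{d,\log k\}\log(1/\epsilon))$ on HSTs. A recent preprint \cite{OAI} gives a randomized $O(\log^2h)$ bound on all metrics without extra servers, by way of an $O(\log h)$ bound on HSTs. So for fixed $\epsilon$, even the fractional bounds were linear in $d$ and in $\log h$.

\subsection{Our Results}

Throughout, $0<\epsilon\le1$, $k\ge(1+\epsilon)h$ in all upper bounds, and
\[ L=\ln(10/\epsilon),\qquad \Lambda=L\ln L. \]
Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. We begin with an exponentially stronger lower bound.

\begin{theorem}\label{thm:lb}
For all sufficiently large $d$ and $h$, and every $k\ge h$, there is a depth-$d$ HST on which every randomized algorithm has competitive ratio $\Omega(\sqrt{\min\{d,\log h\}})$.
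\end{theorem}

Our main result matches it.

\begin{theorem}\label{thm:main}
On every depth-$d$ tree there is a deterministic algorithm with ratio $O(\Lambda\sqrt d/\epsilon)$. In particular, the ratio is $O(\sqrt d)$ for $k\ge2h$.
\end{theorem}

For fixed $\epsilon$ and $h\ge2^d$, the worst-case ratio on depth-$d$ trees is therefore $\Theta(\sqrt d)$. Neither randomization nor further servers improve it by more than a constant factor. On HSTs the other term of Theorem~\ref{thm:lb} is tight as well.

\begin{theorem}\label{thm:hst}
On every HST, whatever its depth, there is a deterministic algorithm with ratio $O(\Lambda\sqrt{\log(h+1)}/\epsilon)$.
\end{theorem}

For $k=\lceil(1+\epsilon)h\rceil$ and $h\ge\max\{2^d,1/\epsilon\}$, Theorem~\ref{thm:lb} and \cite{ST} give a deterministic lower bound of $\Omega(\sqrt d+1/\epsilon)$. This sum is correct up to logarithmic factors.

\begin{theorem}\label{thm:eps}
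On every depth-$d$ tree there is a deterministic algorithm with ratio $O\big((\sqrt d+1/\epsilon)\,\Lambda\log 2d\big)$.
\end{theorem}

Our algorithms round a fractional solution, and the rounding does not depend on the depth.

\begin{theorem}\label{thm:round}
On every tree, a fractional or randomized $h$-server algorithm with ratio $c$ yields a deterministic $(h,k)$-server algorithm with ratio $O(c/\epsilon)$.
\end{theorem}

Theorem~1.1 of \cite{OAI} provides $c=O(\log^2(h+1))$ on every metric. With it, we obtain a deterministic ratio of $O(\log^2(h+1)/\epsilon)$ on all trees, including all finite subsets of the line. No other statement in this paper relies on \cite{OAI}.

\medskip\noindent{\bf Techniques.}
We perturb the work function by an independent linear term on each edge and follow the expected minimizer. This adapts the Steiner point method for convex body chasing \cite{BKLLS,Sellke}, and is related to following the perturbed leader \cite{KV}. The movement across an edge turns out to be the influence of that edge's perturbation on the event that the request is uncovered. Only $d$ edges matter for a request, and their total influence is $O(\sqrt d)$, as for monotone Boolean functions \cite{OD}. The lower bound uses majority functions, for which this estimate is tight.

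The rounding combines superadditive thresholds \cite{BCLLM}, level-dependent thresholds \cite{BEJK}, and hysteresis, which Coester and Cosson \cite{CC} used to discretize fractional solutions.

\subsection{Notation and Preliminaries}

Trees are finite and rooted, with positive edge lengths. A \emph{depth-$d$ tree} has all leaves at depth at most $d$. Requests appear at leaves, except in Theorem~\ref{thm:round}, where they may appear at any node. We write $T_v$ for the subtree of $v$ and $\ell_v$ for the length of the edge above $v$. In an \emph{HST}, all edges from a node $p$ to its children have the same length $W_p$, and $W_p\le\ell_p/2$ unless $p$ is the root.

An algorithm has ratio $c$ if its expected cost is at most $c\cdot\OPT+\const$. Here $\OPT$ is the optimal cost with $h$ servers, and $\const$ denotes any quantity independent of the request sequence. Starting positions affect only this constant. Since moves can be postponed, we may either allow or forbid servers to wait at internal nodes.

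A \emph{fractional solution} $x$ distributes mass $h$ over the leaves, and $x_v$ is the mass in $T_v$. For $M\le\infty$ let
\[ \cost_M(x)=\sum_{v\ne\text{root}}\ell_v\cdot\big(\text{total increase of }\min\{x_v,M\}\text{ over time}\big), \]
and let $\cost=\cost_\infty$. Counting decreases instead changes this by $\const$. The usual movement cost of $x$ is thus $2\,\cost(x)$, up to $\const$.

\subsection{Organization}

Section~\ref{sec:lb} contains the lower bound. Section~\ref{sec:alg} describes the algorithm and proves Theorems~\ref{thm:main} and~\ref{thm:round}. The appendix contains a moment estimate and the proofs of Theorems~\ref{thm:hst} and~\ref{thm:eps}.

\section{Lower Bound on depth-$d$ HSTs}\label{sec:lb}

Requests will descend a binary tree at random, in bursts too short for an online algorithm to exploit. The adversary knows which child of each node will be slightly more popular in the near future. It combines these small biases over many levels by a majority vote.

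\medskip\noindent{\bf The tree.}
Let $J\ge1$ and $R=16^J$. For $j=-J,\dots,J$ put
\[ B_j=R^2/4^{|j|}\ge64,\qquad n_j=576\cdot2^{|j|}B_j,\qquad m=\sum_jn_j\le1728R^2. \]
Take a complete binary tree with levels $0,\dots,m$, numbered from the bottom. Divide the levels $m,\dots,1$ into consecutive \emph{stages} $-J,\dots,J$, with stage $-J$ on top and $n_j$ levels in stage $j$. For a level $i$ in stage $j$ let $b_i=B_j$. Put $\lambda_0=1$ and $\lambda_i=\lambda_{i-1}b_i/2$. The edge above a level-$i$ node has length $2\lambda_i$.

Level-$0$ nodes are called \emph{sites}. Attach $R$ leaves to each site by edges of length $1$. Finally, hang $2k$ copies of this tree from a common root. The result is an HST of depth $m+2$.

\medskip\noindent{\bf The requests.}
A \emph{$0$-block} at a site requests each of its leaves once. An \emph{$i$-block} at a level-$i$ node consists of $b_i$ consecutive $(i-1)$-blocks, each at an independent uniformly random child. A \emph{phase} is an $m$-block in a uniformly random copy. It contains $n=R\,2^m\lambda_m$ requests and $n/(R\,2^i\lambda_i)$ blocks of level $i$.

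\begin{lemma}\label{lem:online}
Every online algorithm pays at least $n/2$ per phase in expectation.
\end{lemma}

\begin{proof}
Fix the algorithm's random bits, keep its servers at leaves, and reveal the location of each block when it starts. For a leaf $u$, let $V(u)$ be the conditional expected number of requests to $u$ that remain in the phase.

The unstarted sub-blocks of the running $i$-block contribute the same amount to $V$ at every leaf below its node, and this amount is at most $b_i\lambda_{i-1}/2=\lambda_i$. The running $0$-block contributes at most $\lambda_0$. If the lowest common ancestor of $u$ and $u'$ has level $i\ge1$ (counting the root as level $m+1$), then
\[ |V(u)-V(u')|\le\sum_{i'<i}\lambda_{i'}\le\dist(u,u'). \]
For two leaves of the same site the difference is at most $1$, again at most their distance.

Let $\Phi$ be the sum of $V$ over the online servers. Once the copy is chosen, $\E\Phi\le\lambda_m/2\le n/2$, and at the end of the phase $\Phi=0$. Later random choices preserve $\Phi$ in expectation. A move raises $\Phi$ by at most its cost, and each completed request lowers $\Phi$ by at least $1$. The claim follows.
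\end{proof}

\noindent{\bf Sign patterns.}
When a block starts at a node, let the node \emph{favor} the child that will receive more of its sub-blocks. Ties, and nodes without a block so far in the phase, favor the left child. The \emph{pattern} of a site has one sign for each of its $m$ ancestors in the copy: $+1$ if the site lies below the favored child, and $-1$ otherwise. At all times this is a bijection between the sites of the copy and $\{\pm1\}^m$.

Consider a block at a fixed position in the phase. Its signs at the levels above it are independent, because they are determined by the choices of different enclosing blocks. The sign at level $i$ has mean $\E|S|/b_i$, where $S$ is a sum of $b_i$ uniform signs. Since $\E S^2=b_i$ and $\E S^4\le3b_i^2$, this mean lies in $[(3b_i)^{-1/2},b_i^{-1/2}]$. Call such signs \emph{biased}.

Stage $j$ \emph{passes} if its signs sum to at least $t_j=n_j/(2\sqrt{3B_j})$. Let $A$ be the set of patterns in which at least $J+1$ stages pass. This set is monotone. Let $\pi_i$ be the probability that flipping sign $i$ changes membership in $A$, when the signs above level $i$ are biased and those below are uniform.

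\begin{lemma}\label{lem:A}
We have $|A|\le2^m/R$. A biased pattern lies outside $A$ with probability at most $1/R$. Moreover, $\sum_i\pi_i/b_i=O(1/R)$.
\end{lemma}

\begin{proof}
Say that a stage \emph{errs} if it is uniform and passes, or is biased and does not pass. By Chebyshev's inequality, stage $j$ errs with probability at most $n_j/t_j^2=2^{-|j|}/48$. These bounds sum to at most $1/16$. By independence, $a$ or more stages err with probability at most $16^{-a}$. Taking $a=J+1$ proves the first two claims.

Let level $i$ lie in stage $j$. For sign $i$ to matter, two independent events must occur. First, exactly $J$ of the other stages must pass. Without errors $J+j$ of them would pass, so this has probability at most $16^{-|j|}$. Second, the other signs of stage $j$ must have one particular sum. They are independent with means in $[0,1/8]$, so this has probability $O(n_j^{-1/2})$. Hence
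\[ \sum_i\frac{\pi_i}{b_i}=O\Big(\sum_j\frac{\sqrt{n_j}}{B_j}\,16^{-|j|}\Big)=O\Big(\frac1R\sum_j2^{3|j|/2}\,16^{-|j|}\Big)=O(1/R).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Choose the largest $J$ with $1728R^2+2\le\min\{d,\log_2h\}$. The adversary keeps a server on every leaf of every site whose current pattern is in $A$. One more server visits the site of each $0$-block and serves the block if the site is uncovered. This takes $R|A|+1\le2^m+1\le h$ servers. The expected cost of a phase has four parts.
\begin{enumerate}
\item Bringing the servers to the chosen copy costs $O(2^m\lambda_m)=O(n/R)$.
\item The extra server travels $O(\lambda_i)$ at the start of each $i$-block. In total this is $\sum_iO(n/(R2^i))=O(n/R)$.
\item Requests at uncovered sites cost $O(1)$ each, so $O(n/R)$ in total by Lemma~\ref{lem:A}.
\item At the start of an $i$-block, its node may change its favored child. Then equally many sites below it enter and leave $A$, in expectation at most $2^{i-1}\pi_i$. For each pair of such sites, $R$ servers move a distance $O(\lambda_{i-1})$. Over all $i$-blocks this costs $O(n\pi_i/b_i)$, and over all levels $O(n/R)$ by Lemma~\ref{lem:A}.
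\end{enumerate}
Repeating phases and using Lemma~\ref{lem:online} gives the ratio $\Omega(R)$.
\end{proof}

\section{Algorithm for depth-$d$ trees}\label{sec:alg}

Put $\eta=\epsilon/10=e^{-L}$. The first stage of the algorithm maintains a fractional solution of mass $h$ that brings mass at least $1-\eta$ to each request. The second stage turns it into $k$ whole servers. Both stages are deterministic; probability is used only to define averages.

\subsection{Algorithm Description}

\noindent{\bf The perturbation.}
Let $\Gamma(D)=(\sqrt{DL}+L)\ln L$, so that $\Gamma(D)\le2\Lambda\sqrt D$ for $D\ge1$. We need a density on $[-1,1]$ with a small logarithmic derivative. The following lemma is proved in Appendix~\ref{app:score}.

\begin{lemma}\label{lem:score}
There is an even, absolutely continuous probability density $\rho$ on $[-1,1]$, vanishing exactly at $\pm1$, with the following property. Let $\theta_v$ be independent with density $\rho$, and let $\sigma_v=-\rho'(\theta_v)/\rho(\theta_v)$. For every finite index set $Q$ and every event $\mathcal A$ of probability $q\ge\eta$, the quantity $\E[\one_{\mathcal A}\sum_{v\in Q}\sigma_v]$ is both
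\[ O\big(q\,\Gamma(|Q|)\big)\qquad\text{and}\qquad O\big(\sqrt{(1-q)|Q|}\,\ln L\big). \]
\end{lemma}

We use one variable $\theta_v$ for each non-root node $v$.

\medskip\noindent{\bf The fractional stage.}
A \emph{configuration} $y$ places $h$ servers on leaves, with repetitions allowed. Let $y_v$ be their number in $T_v$, and write $r\in y$ if $y_r\ge1$. Put
\[ \dist(y,y')=\sum_v\ell_v|y_v-y'_v|,\qquad\ip{\theta,y}=\sum_v\theta_v\ell_vy_v. \]
The algorithm assigns a \emph{penalty} $s_t\ge0$ to the $t$-th request $r_t$. It maintains the work function of an adversary who may skip a request by paying its penalty:
\[ w_0(y)=\dist(y^{\rm init},y),\qquad w_t(y)=\min_{y'}\big\{w_{t-1}(y')+s_t\one[r_t\notin y']+\dist(y',y)\big\}, \]
where $y^{\rm init}$ is the adversary's starting configuration. When $r=r_t$ arrives, define for $s\ge0$
\[ F^s(\theta)=\min_y\big\{w_{t-1}(y)+s\one[r\notin y]+\ip{\theta,y}\big\}. \]
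The minimizer $y^s(\theta)$ is unique for almost every $\theta$. Let
\[ x(s)=\E\,y^s(\theta),\qquad q(s)=\Pr[r\notin y^s(\theta)]. \]
The algorithm raises $s$ from $0$ and follows $x(s)$ until $q(s)\le\eta$. The final value of $s$ is the penalty $s_t$. At that moment $x_r\ge1-\eta$.

\medskip\noindent{\bf The rounding stage.}
For $0\le i\le d+1$ let $a_i=1-5\eta+i\eta/d$. For a node $v$ of depth $i$ and an integer $j\ge1$, define the thresholds
\[ g_v(j)=a_ij+\eta,\qquad f_v(j)=a_{i+1}j+2\eta. \]
They satisfy $j/2\le g_v(j)<f_v(j)\le(1-\eta)j$, and both increase with the depth of $v$. Let $z_v$ be the number of real servers in $T_v$. Initially all $k$ servers are at the root. After $x$ has been updated for the request $r$, perform two steps.
\begin{enumerate}
\item \emph{Release.} Visit the non-root nodes bottom-up. While $z_v\ge1$ and $x_v<g_v(z_v)$, move a server from $v$ to its parent.
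\item \emph{Serve.} If $r$ has no server, fetch one from the lowest ancestor of $r$ at which a server is located.
\end{enumerate}

\subsection{Analysis}

\subsubsection{The fractional stage}

Fix a request $r$. Let $F^\infty(\theta)$ be the minimum of $w_{t-1}(y)+\ip{\theta,y}$ over $y\ni r$, and let $y^\infty(\theta)$ be its minimizer. The function $\delta=F^\infty-F^0$ is nonnegative, bounded and Lipschitz, and
\begin{equation}\label{eq:F}
F^s=F^0+\min\{s,\delta\}.
\end{equation}
For almost every $\theta$, we have $y^s=y^0\not\ni r$ if $\delta>s$, and $y^s=y^\infty$ otherwise. Hence $q(s)=\Pr[\delta>s]$, and $s_t$ is well defined and finite. Also, almost everywhere,
\begin{equation}\label{eq:grad}
\partial F^s/\partial\theta_v=\ell_vy^s_v.
\end{equation}

\begin{lemma}\label{lem:dual}
Each request starts with the solution $x$ at which the previous one ended. Moreover, $\sum_t\int_0^{s_t}q(s)\,ds\le\OPT$.
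\end{lemma}

\begin{proof}
Let $F_t(\theta)=\min_y\{w_t(y)+\ip{\theta,y}\}$. For request $t$ we have $F^0=F_{t-1}$. Since $|\ip{\theta,y-y'}|\le\dist(y,y')$, the last move in the definition of $w_t$ never helps, so $F^{s_t}=F_t$. With \eqref{eq:grad}, this gives the first claim.

By \eqref{eq:F}, $\E F_t-\E F_{t-1}=\int_0^{s_t}q(s)\,ds$. We have $\E F_0=\E\ip{\theta,y^{\rm init}}=0$. If $y^*$ is the final configuration of an optimal solution, then after the last request $\E F_t\le w_t(y^*)+\E\ip{\theta,y^*}\le\OPT$.
\end{proof}

The next lemma rests on the quasiconvexity of work functions \cite{KP}. We include a proof because of the penalties.

\begin{lemma}\label{lem:mono}
As $s$ grows, the mass at every leaf other than $r$ is nonincreasing.
\end{lemma}

\begin{proof}
Up to an additive constant, $w_{t-1}(y)$ is the minimum cost of an integer flow from $y^{\rm init}$ to $y$ in a layered network. Each layer is a copy of the leaves, and arcs between consecutive layers cost the distance. The copy of $r_i$ in layer $i$ is split into two nodes joined by two arcs. One has capacity $1$ and cost $-s_i$, and the other is free and uncapacitated.

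Fix $\theta$ with unique minimizers $y=y^0\not\ni r$ and $y'=y^\infty$, and let $\varphi,\varphi'$ be optimal flows for them. Decompose $\varphi'-\varphi$ into unit paths and cycles that agree with its sign on every arc. Since $y'_r>y_r$, some path $\pi$ ends at the last-layer copy of $r$. It starts at the last-layer copy of another leaf $u$. The flows $\varphi+\pi$ and $\varphi'-\pi$ are feasible and have the same total cost as $\varphi$ and $\varphi'$. So $G=w_{t-1}+\ip{\theta,\cdot}$ satisfies
\[ G(y-u+r)+G(y'+u-r)\le G(y)+G(y'). \]
As $y$ minimizes $G$, we get $G(y-u+r)\le G(y')$, and uniqueness gives $y'=y-u+r$. Thus the only change in $y^s(\theta)$ is that one server moves to $r$.
\end{proof}

Let $P$ be the set of non-root nodes on the path from the root to $r$. By Lemma~\ref{lem:mono}, $x_v$ is nondecreasing for $v\in P$ and nonincreasing for $v\notin P$. A dot denotes the derivative in $s$.

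\begin{lemma}\label{lem:speed}
Each $x_v$ is Lipschitz in $s$. For almost every $s<s_t$ and every $Q\subseteq P$, the sum $\sum_{v\in Q}\ell_v\dot x_v$ is both $O(q\,\Gamma(|Q|))$ and $O(\sqrt{(1-q)|Q|}\ln L)$, where $q=q(s)$.
\end{lemma}

\begin{proof}
Use \eqref{eq:F} and \eqref{eq:grad}, and integrate by parts in $\theta_v$. There is no boundary term, because $\rho(\pm1)=0$. We obtain
\[ \ell_v\big(x_v(s)-x_v(0)\big)=\E\,\frac{\partial\min\{s,\delta\}}{\partial\theta_v}=\E\big[\sigma_v\min\{s,\delta\}\big]=\int_0^s\E\big[\sigma_v\one[\delta>s']\big]\,ds'. \]
Hence $\sum_{v\in Q}\ell_v\dot x_v=\E[\one[\delta>s]\sum_{v\in Q}\sigma_v]$. The event $\delta>s$ has probability $q(s)>\eta$, so Lemma~\ref{lem:score} applies.
\end{proof}

Taking $Q=P$ and using Lemma~\ref{lem:dual}, we conclude that
\begin{equation}\label{eq:frac}
\cost(x)=O(\Gamma(d))\cdot\OPT.
\end{equation}

\subsubsection{The rounding stage}

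\begin{lemma}\label{lem:round}
Let $x$ be any online fractional solution on a depth-$d$ tree with $x_r\ge1-\eta$ after each request $r$. Edges of length zero are allowed. Then the rounding stage is well defined, and with $M=d/\eta$ its cost is
\[ O\big(\cost(x)+\epsilon^{-1}\cost_M(x)\big)+\const. \]
\end{lemma}

\begin{proof}
\emph{Release is possible.} Suppose that $v$ has depth $i$, that $z_v\ge1$, and that no server is located at $v$. Its children $c$ have already been processed, so
\[ x_v\ge\sum_{c:\,z_c\ge1}g_c(z_c)\ge a_{i+1}z_v+\eta\ge g_v(z_v). \]
So no release from $v$ is called for.

\emph{Whenever $z_v$ increases, its new value satisfies $x_v\ge f_v(z_v)$.} We use induction along the path of the fetched server, from $r$ upward. At the leaf, $x_r\ge1-\eta\ge f_r(1)$. Any other node $v$ whose count increases holds no server itself, so $z_v$ is the sum of its children's counts. If only the child $c$ on the path has a nonzero count, then $x_v\ge x_c\ge f_c(z_c)\ge f_v(z_v)$. Otherwise at least two children have nonzero counts, and
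\[ x_v\ge\sum_{c:\,z_c\ge1}g_c(z_c)\ge a_{i+1}z_v+2\eta=f_v(z_v). \]

\emph{A server can be fetched.} If no ancestor of $r$ held a server, we could add a $(k+1)$-st server at $r$ and continue this induction to the root. That would give $h\ge f_{\rm root}(k+1)>(1-\epsilon/2)(1+\epsilon)h\ge h$, a contradiction.

\emph{Cost.} Up to a factor $2$ and $\const$, it suffices to count upward moves. Consider a decrease of $z_v$ from $j$ to $j-1$. Since the last increase of $z_v$ to $j$, the value $x_v$ has crossed the interval $I_j=[g_v(j),f_v(j)]$ downward. For a fixed $j$ these crossings are disjoint in time. The length of $I_j$ is $\Delta_j=\eta+j\eta/d$. So the number of upward moves from $v$ is at most the integral of
\[ \omega(\xi)=\sum_{j:\,\xi\in I_j}1/\Delta_j \]
over all intervals through which $x_v$ decreases, counted with multiplicity.

Let $j_0$ be the largest index with $\xi\in I_{j_0}$, and let $\xi\in I_j$. Then $j\ge\xi\ge j_0/2$, so $\Delta_j\ge\Delta_{j_0}/2$. Also $(j_0-j)/2\le g_v(j_0)-g_v(j)\le\Delta_j\le\Delta_{j_0}$, so there are at most $1+2\Delta_{j_0}$ such indices $j$. Hence $\omega(\xi)\le4+2/\Delta_{j_0}$. We always have $\Delta_{j_0}\ge\eta$, and $\Delta_{j_0}\ge1$ if $\xi\ge M$. Therefore $\omega(\xi)\le6+(2/\eta)\one[\xi<M]$, which proves the lemma.
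\end{proof}

\subsubsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:round}}

Since $\cost_M\le\cost$, the rounding stage pays $O(\cost(x)/\epsilon)+\const$, whatever the depth. With \eqref{eq:frac} this gives the ratio $O(\Gamma(d)/\epsilon)$ and proves Theorem~\ref{thm:main}.

For Theorem~\ref{thm:round}, attach a leaf to every node by an edge of length zero, and move the node's requests and mass to that leaf. The expected server counts of a randomized algorithm form an online fractional solution of no greater cost. Now apply Lemma~\ref{lem:round}.\qed

\section{Concluding Remarks}

The dependence on the depth is now known up to a constant factor for every fixed $\epsilon$. Some questions remain.
\begin{itemize}
\item What is the exact order when $\epsilon\to0$? We have not closed the logarithmic gap between $\Omega(\sqrt d+1/\epsilon)$ and Theorem~\ref{thm:eps}.
\item The algorithm of \cite{BEJK} is memoryless and does not need to know $h$. Ours needs $h$ and $\epsilon$ and averages over minimizers of a work function. Can a simple, efficient algorithm achieve $O(\sqrt d)$?
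\item Does Theorem~\ref{thm:round} extend to general metrics with a polylogarithmic loss? We know no deterministic $o(h)$ bound there.
\end{itemize}

\appendix
\section{Algorithm}

\subsection{Proof of Lemma~\ref{lem:score}}\label{app:score}

Let $m\ge4$ be the smallest even integer that is at least $L$, and let $\gamma=1/\ln m<1$. Let $\xi$ be a standard exponential variable, and let $\theta=\pm(1-(1+\xi)^{-\gamma})$ with a uniform sign. Then
\[ \rho(\theta)=\frac{e^{-\xi}(1+\xi)^{1+\gamma}}{2\gamma},\qquad \sigma=\pm\frac{(\xi-\gamma)(1+\xi)^\gamma}{\gamma}. \]
So $\rho$ has the stated regularity, $\sigma$ is symmetric, and $|\sigma|\le(1+\xi)^{1+\gamma}/\gamma$. For $1\le j\le m$ we have $\|1+\xi\|_{2j}\le3j$ and $j^\gamma\le e$. Hence $\|\sigma\|_j\le9ej\ln m$, and $\E|\sigma|^j\le\beta^jj!$ with $\beta=9e^2\ln m$.

Let $D=|Q|\ge1$, and let $S$ be a sum of $D$ independent standard Laplace variables, whose even moments are $j!$. Odd moments vanish, so expanding the $m$-th power gives $\|\sum_Q\sigma_v\|_m\le\beta\|S\|_m$. For $0<\lambda\le1/2$,
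\[ \E S^m\le m!\,\lambda^{-m}\,\E\cosh(\lambda S)=m!\,\lambda^{-m}(1-\lambda^2)^{-D}\le(m/\lambda)^me^{2D\lambda^2}. \]
The choice $\lambda=\min\{1/2,\sqrt{m/D}\}$ yields $\|S\|_m=O(\sqrt{mD}+m)$. Since $q\ge e^{-m}$, H\"older's inequality gives
\[ \E\Big[\one_{\mathcal A}\sum_Q\sigma_v\Big]\le q^{1-1/m}\beta\|S\|_m=O(q\,\Gamma(D)). \]
For the second bound, replace $\one_{\mathcal A}$ by $\one_{\mathcal A}-1$, which does not change the expectation. Then apply Cauchy--Schwarz with $\|\sum_Q\sigma_v\|_2=O(\sqrt D\ln L)$.\qed

\subsection{Algorithm for HSTs}

On an HST, a potential pays for most edges of the path $P$. It is in the spirit of the weighted depth potential of \cite{BCLLM}.

\begin{lemma}\label{lem:hst}
On an HST, the fractional stage satisfies the following.
\begin{enumerate}
\item[(a)] For every finite $M\ge2$, $\cost_M(x)=O(\Gamma(\log M))\cdot\OPT+\const$.
\item[(b)] Suppose that one child of each internal node is marked, and every root-leaf path has at most $D$ unmarked non-root nodes. Then $\cost(x)=O(\Gamma(D))\cdot\OPT+\const$.
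\end{enumerate}
\end{lemma}

\begin{proof}
Let $P'=\{v\in P:x_v<M\}$ in (a), and $P'=P$ in (b). The cost in question accrues at the rate $S=\sum_{v\in P'}\ell_v\dot x_v$. We define a set $Q\subseteq P'$, and a Lipschitz function $\Psi_p(x)\ge0$ for each internal node $p$, such that for almost every $s$:
\begin{itemize}
\item if $p$ has a child $c\in Q$, then $\dot\Psi_p\le\dot x_c$;
\item if $p$ has a child $c\in P'\setminus Q$, then $\dot\Psi_p=\dot x_p-\dot x_c$, and $p$ is the root or lies in $P'$;
\item in all other cases $\dot\Psi_p\le0$.
\end{itemize}
Let $\Psi=\sum_pW_p\Psi_p$ and $S_Q=\sum_{v\in Q}\ell_v\dot x_v$. Since $W_p\le\ell_p/2$ and the mass at the root is constant, these properties give
\[ \dot\Psi\le S_Q+S/2-(S-S_Q),\qquad\text{that is,}\qquad S\le4S_Q-2\dot\Psi. \]
By Lemma~\ref{lem:dual}, it then suffices to bound $S_Q$ by $O(q\,\Gamma(\log M))$ in (a) and by $O(q\,\Gamma(D))$ in (b).

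We use the following consequence of Lemma~\ref{lem:mono}. For a child $c'$ of $p$, the difference $x_p-x_{c'}$ is nonincreasing unless $p$ has another child $c\in P$. In that case its derivative is at most $\dot x_c$.

For (b), let $\Psi_p=x_p-x_{c'}$ with $c'$ the marked child, and let $Q$ be the set of unmarked nodes of $P$. The three properties follow, and Lemma~\ref{lem:speed} bounds $S_Q$.

For (a), let $\Psi_p=\min\{M,\min_{c'}(x_p-x_{c'})\}$. Call a child $c$ of $p$ \emph{light} if $x_c\le x_p/2$. Let $Q$ consist of the light nodes of $P'$ and the highest node of $P'$. Almost everywhere, $\dot\Psi_p$ equals the derivative of each term that attains the minimum. So the first property holds.

If $p$ has a child $c\in P'\setminus Q$, then $x_p-x_c<x_c<M$. The minimum is then $x_p-x_c$, which gives the second property. Finally, suppose $\dot\Psi_p>0$. Then $p$ has a child $c\in P$, and neither $M$ nor $x_p-x_c$ attains the minimum. Hence $x_c\le\Psi_p<\min\{M,x_p-x_c\}$, so $c\in Q$. This gives the third property.

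If $q=1$, then $S_Q=0$ by Lemma~\ref{lem:speed}. Otherwise, the mass at least halves at each light node and $x_r\ge1-q$, so $|Q|\le\log_2(M/(1-q))+2$. For $q\le1/2$ we get $|Q|\le\log_2M+3$ and use the first bound of Lemma~\ref{lem:speed}. For $q>1/2$ we get $(1-q)|Q|\le\log_2M+3$ and use the second. In both cases $S_Q=O(q\,\Gamma(\log M))$.
\end{proof}

Theorem~\ref{thm:hst} follows from part (a) with $M=h+1$ and Lemma~\ref{lem:round}.

\subsection{Algorithm for small $\epsilon$}

We now prove Theorem~\ref{thm:eps}. In Lemma~\ref{lem:round}, only subtrees of small mass incur the factor $1/\epsilon$, and on HSTs Lemma~\ref{lem:hst}(a) makes these cheap. To transfer this to a depth-$d$ tree $T$, we average over $d$ HSTs obtained from shifted partitions, following the embedding method of \cite{Bartal}.

\medskip\noindent{\bf The HSTs.}
Fix $i\in\{0,\dots,d-1\}$. For $j\in\mathbb Z$, let $D_j(v)$ be the total length of those edges between the root and $v$ that have length at least $2^j/d$. The edge from $v$ to its parent $p$ is \emph{cut at scale $j$} if the interval $(D_j(p),D_j(v)]$ meets $2^j(\mathbb Z+i/d)$. A \emph{$j$-cluster} is a component left after deleting all edges that are cut at some scale $j'\ge j$. Every node of a $j$-cluster is at distance less than $2^{j+1}$ from the cluster's top node. Indeed, the edges counted by $D_j$ contribute less than $2^j$, and the others at most $d\cdot2^j/d$.

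Let $j$ range from a value with $2^{j+2}\le\min_v\ell_v$, where clusters are single nodes, to a value with $2^j>d\max_v\ell_v$, where the only cluster is $T$. The nodes of the HST $H_i$ are the $j$-clusters that contain a leaf of $T$, taken separately for each $j$. A $j$-cluster is joined to its $(j+1)$-cluster by an edge of length $2^j$. The leaves of $H_i$ are those of $T$.

If $j$ is the largest scale that separates two leaves, their distance in $H_i$ is less than $2^{j+2}$, and some edge between them in $T$ is cut at scale $j$. An edge of length $\ell$ is never cut when $2^j>d\ell$. Otherwise it is cut for at most a fraction $2\ell/2^j$ of the values of $i$. Summing over the scales, the average distance in $H_i$ is $O(\log2d)$ times the distance in $T$. So the optimum in $H_i$ is $O(\log2d)\cdot\OPT$ on average.

In each cluster, mark the child that contains its top node, or any child if that one is not in $H_i$. At every unmarked node on the way to a leaf $r$, the top node moves to a strictly lower node on the path to $r$ in $T$. So Lemma~\ref{lem:hst}(b) applies with $D=d$.

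\medskip\noindent{\bf Returning to $T$.}
Let $x^i$ be the fractional solution computed on $H_i$. We claim that, for every $M'\le\infty$, $\cost_{M'}(x^i)$ in $T$ is at most four times $\cost_{M'}(x^i)$ in $H_i$.

Consider mass flowing from a leaf $u$ to the request $r$. Per unit, its cost $\lambda$ in $T$ is the total length of the edges above those $v\in P$ that have $x^i_v<M'$ and $u\notin T_v$. These nodes form a bottom segment of $P$. Assume that it is nonempty, and let $v$ be its highest node. Choose $j$ with $2^{j+1}\le\lambda<2^{j+2}$. The top node of the $j$-cluster of $r$ is closer to $r$ than $\lambda$, so this cluster lies inside $T_v$. It therefore has mass less than $M'$ and does not contain $u$. The flow pays $2^j>\lambda/4$ for entering it, which proves the claim.

Let $x$ be the average of the $x^i$, updated one after another at each request. Then $x_r\ge1-\eta$ after each request. Let $M=d/\eta$. Since $x_v<M$ implies $x^i_v<dM$, the quantity $\cost_M(x)$ is at most the average of $\cost_{dM}(x^i)$ in $T$. Likewise, $\cost(x)$ is at most the average of $\cost(x^i)$. Rounding $x$ on $T$, Lemmas~\ref{lem:round} and~\ref{lem:hst} give the ratio
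\[ O(\log2d)\cdot\big(\Gamma(d)+\epsilon^{-1}\Gamma(\log(d^2/\eta))\big). \]
Here $\Gamma(\log(d^2/\eta))=O((\sqrt{L\log d}+L)\ln L)$. Distinguishing the cases $d\le\epsilon^{-4}$ and $d>\epsilon^{-4}$ shows that $\epsilon^{-1}\sqrt{\log d}=O(\sqrt d+\epsilon^{-1}\sqrt L)$. The ratio is therefore $O((\sqrt d+1/\epsilon)\,\Lambda\log2d)$.\qed

\end{document}
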